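\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Morse}{\mathrm{Morse}}

\begin{document}

\title[The strong Arnold conjecture in dimension four]
{Hamiltonian fixed points below the Morse number in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed symplectic $4$-manifolds carrying non degenerate Hamiltonian diffeomorphisms whose number of fixed points is smaller than the Morse number, by an arbitrarily large amount. The non degenerate strong Arnold conjecture, which is true for surfaces, therefore fails in the very next dimension. The proof shows that a Hamiltonian diffeomorphism can pay for the fundamental group with relations instead of generators.

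\bigskip

\noindent\textsc{Résumé.}
Nous construisons, sur des variétés symplectiques fermées de dimension $4$, des difféomorphismes hamiltoniens non dégénérés dont le nombre de points fixes est inférieur au nombre de Morse, l'écart étant arbitrairement grand.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the results}

Let $\rho(G)$ denote the least number of generators of a group $G$. A Morse function on a closed manifold $M$ has at least $\rho(\pi_1(M))$ critical points of index $1$. This is the simplest constraint on the Morse number $\Morse(M)$, the least number of critical points of a Morse function, that chain complexes do not detect.

The strong Arnold conjecture \cite{Arnold} predicts that a non degenerate Hamiltonian diffeomorphism of a closed symplectic manifold has at least $\Morse(M)$ fixed points. It thus asks whether fixed points are subject to the same non Abelian constraint. Barraud \cite{Barraud} generated the fundamental group by Floer moduli spaces, but his estimate counts fixed points with multiplicities. A counterexample to the conjecture was recently found in dimension twelve \cite{OpenAI12}, by means of the Whitney trick. On surfaces the conjecture is true \cite{Floer}. This paper settles the case of dimension four, where the Whitney trick is not available.

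\begin{theorem}\label{thm:main}
For every integer $D$, there are a closed connected symplectic $4$-manifold $M$ and a Hamiltonian diffeomorphism $\phi$ of $M$, all of whose fixed points are non degenerate and have contractible orbits, such that
$$
\sharp\Fix(\phi)\leq \Morse(M)-D.
$$
\end{theorem}

This follows from a construction that applies to every closed symplectic $4$-manifold. We attach to a group $G$ a number $\rho^+(G)\le\rho(G)$ (definition \ref{def:system}). Roughly speaking, it is the cost of generating $G$ when one may adjoin unknowns free of charge, but has to pay for each equation tying them to $G$.

\begin{theorem}\label{thm:rough}
Every closed connected symplectic $4$-manifold with fundamental group $G$ has a blow-up $M$ carrying a non degenerate Hamiltonian diffeomorphism with exactly
$$
\chi(M)+2\rho(G)+2\rho^+(G)
$$
fixed points.
\end{theorem}

A Morse function on $M$ needs $\chi(M)+4\rho(G)$ critical points, so it remains to separate the two invariants.

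\begin{theorem}\label{thm:groups}
For every $n\ge1$, there is a finitely presented virtually free group $G_n$ with $\rho(G_n)\geq 4n$ and $\rho^+(G_n)\leq 3n+3$.
\end{theorem}

The mechanism behind theorem \ref{thm:rough} is the following. We arrange that the diffeomorphism is the identity on a cobordism containing the unwanted $1$-handles of a Morse function. These handles could be cancelled if the lower boundary of the cobordism carried its whole fundamental group. A function cannot acquire new loops in a sublevel set without new critical points. A Hamiltonian, however, can be lowered on a displaced set without any fixed point being created. This lets us add loops to the lower boundary at no cost: they are the unknowns. The equations are then imposed by symplectic discs, and an explicit planar model shows that each disc costs exactly one fixed point of odd index.

\begin{remark}
Our manifolds are not minimal, since blow-ups supply the spare $2$-handles used for the cancellations. We make no claim about symplectically aspherical $4$-manifolds, nor about the stable Morse number.
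\end{remark}

\subsection*{Relation to the Arnold conjecture and other results}

The homological forms of the conjecture are theorems, from the work of Conley--Zehnder \cite{CZ} and Floer \cite{Floer} to the integral bound of Bai--Xu \cite{BaiXu}. Bounds involving the fundamental group are due to Barraud \cite{Barraud} and to Ono--Pajitnov \cite{OP}, who use the number $\delta(G)$ of generators of the augmentation ideal. When $\omega$ and $c_1$ vanish on $\pi_2$, Dimitroglou Rizell and Golovko \cite{DG} proved that the stable Morse number is a lower bound. Damian \cite{Damian} showed that this number can be smaller than the Morse number.

The closest earlier result is the counterexample of \cite{OpenAI12}. It lives on $X^4\times(S^2)^4$, and uses the eight extra dimensions to realize a stable Morse function on $X$. A simply connected counterexample in dimension twenty-two is given in \cite{OpenAI22}. We share with \cite{OpenAI12} the lower bound \eqref{eq:morse} and the use of Gompf's realization theorem. Having no extra dimensions, we need a different construction and different groups.

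In dimension four, counterexamples were known for Hamiltonian homeomorphisms \cite{BHS} and for the degenerate form of the conjecture \cite{Jiao}; see also \cite{JY,OpenAI6} in higher dimensions. They go below the sum of the Betti numbers, and so cannot be made non degenerate without new fixed points appearing.

Three ideas are borrowed. The remark that a modification supported in a displaced set creates no fixed point is classical in proofs of the energy--capacity inequality \cite{HZ}. Saving relations by playing coprime orders against each other goes back at least to Hog, Lustig and Metzler \cite{HLM}. The lower bound on $\rho(G_n)$ is of the kind established by Weidmann for malnormal amalgams \cite{Weidmann}; we include a direct proof by folds.

\subsection{Organization of the paper}

Section \ref{sec:defs} defines $\rho^+$, deduces theorem \ref{thm:main} from the two other theorems, and proves a lemma on handles. Section \ref{sec:models} builds two models in the plane. Section \ref{sec:construction} assembles them and proves theorem \ref{thm:rough}. Section \ref{sec:groups}, which is independent of sections \ref{sec:models} and \ref{sec:construction}, proves theorem \ref{thm:groups}.

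\section{Main definitions and statements}\label{sec:defs}

\subsection{Preliminaries}

All functions are smooth, and cutoff functions take values in $[0,1]$. A \emph{blow-up} is a symplectic blow-up of small size at finitely many points. Smoothly, it is a connected sum with copies of $\overline{\mathbb{CP}}{}^2$, and it does not change the fundamental group.

A \emph{pair} is a couple $H=(H_1,H_2)$ of autonomous Hamiltonians. It defines the Hamiltonian diffeomorphism $\phi_H=\phi^1_{H_2}\circ\phi^1_{H_1}$. An \emph{orbit} of $H$ is a path parametrized by $[0,2]$ that follows the flow of $H_1$ for unit time, and then that of $H_2$. Closed orbits correspond to fixed points of $\phi_H$. Inequalities between pairs are meant for both components, and a function $h$ is identified with the pair $(h,h)$.

The \emph{sign} of a non degenerate fixed point is that of $\det(1-d\phi)$. If a non degenerate Hamiltonian diffeomorphism of a closed manifold $M$ has $n_-$ negative fixed points, the Lefschetz formula gives
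\begin{equation}\label{eq:lefschetz}
\sharp\Fix(\phi)=\chi(M)+2n_-.
\end{equation}
On a closed connected $4$-manifold, a Morse function has at least $\rho(\pi_1(M))$ critical points in each of the indices $1$ and $3$. Hence
\begin{equation}\label{eq:morse}
\Morse(M)\geq\chi(M)+4\rho(\pi_1(M)).
\end{equation}

We use repeatedly the standard fact that the closed orbits of a $C^2$-small function are constant, and that a non degenerate critical point of index $i$ is then a non degenerate fixed point of sign $(-1)^i$. This also holds locally: for small perturbations of a function, near a compact set on which its first two derivatives vanish.

\subsection{Generating systems}

\begin{definition}\label{def:system}
A \emph{generating system of type $(l,k)$} for a group $G$ consists of elements $a_1,\dots,a_l$ of $G$, letters $t_1,\dots,t_m$, values $g_1,\dots,g_m$ in $G$, and words $v_1,\dots,v_k$ in the free product $G*\langle t_1,\dots,t_m\rangle$, such that
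\begin{enumerate}
\item each $v_i$ becomes trivial in $G$ under the substitution $t_j\mapsto g_j$;
\item the group
$E=(G*\langle t_1,\dots,t_m\rangle)/\langle\!\langle v_1,\dots,v_k\rangle\!\rangle$
is generated by $a_1,\dots,a_l,t_1,\dots,t_m$.
\end{enumerate}
The system is \emph{positive} if no $t_j^{-1}$ occurs in the words. We let $\rho^+(G)$ be the least value of $l+k$ over all positive systems.
\end{definition}

The number $m$ of letters is not counted. Taking $m=k=0$ shows that $\rho^+(G)\leq\rho(G)$.

\begin{remark}\label{rk:positive}
A system of type $(l,k)$ gives a positive one of type $(l,k+1)$. Add a letter $t_0$ with value $(g_1\cdots g_m)^{-1}$ and the word $t_0t_1\cdots t_m$, then replace each $t_j^{-1}$ by $t_{j+1}\cdots t_mt_0\cdots t_{j-1}$. The group $E$ is unchanged.
\end{remark}

By \eqref{eq:lefschetz}, theorem \ref{thm:rough} is contained in the following statement.

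\begin{theorem}\label{thm:precise}
Let $M_0$ be a closed connected symplectic $4$-manifold with fundamental group $G$. Some blow-up of $M_0$ carries a Hamiltonian diffeomorphism whose fixed points are all non degenerate, with contractible orbits, and of which exactly $\rho(G)+\rho^+(G)$ are negative.
\end{theorem}

\subsection{Application}

\begin{proof}[Proof of theorem \ref{thm:main}]
By Gompf's theorem \cite{Gompf}, every finitely presented group is the fundamental group of a closed connected symplectic $4$-manifold. Apply theorem \ref{thm:precise} to such a manifold for the group $G_n$ of theorem \ref{thm:groups}. By \eqref{eq:lefschetz} and \eqref{eq:morse},
$$
\Morse(M)-\sharp\Fix(\phi)\geq 2\rho(G_n)-2\rho^+(G_n)\geq 2n-6. \qedhere
$$
\end{proof}

\subsection{More notations and tools}

By a \emph{cobordism} we mean a compact connected oriented $4$-manifold $B$ with corners, together with a Morse function $h:B\to[-1,1]$. Its boundary consists of the regular levels $\partial_\pm B=h^{-1}(\pm1)$ and of a lateral part, possibly empty, which is a union of gradient lines running from $\partial_-B$ to $\partial_+B$. The next lemma is an exercise in handle calculus \cite[\S5.1]{GS}.

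\begin{lemma}\label{lem:handles}
Let $(B,h)$ be a cobordism with no critical point of index $0$ or $4$. Suppose that $\partial_-B$ is connected and that $\pi_1(\partial_-B)\to\pi_1(B)$ is onto. Then some blow-up of $B$ has a Morse function, equal to $h$ near the boundary, with no critical point of index $0$, $1$ or $4$, and with as many of index $3$ as $h$.
\end{lemma}

\begin{proof}
Order the handles by index, and let $V$ be the level just above the $1$-handles. Fix a $1$-handle. By assumption there is a knot $\gamma\subset V$, null-homotopic in $B$, that runs once over this handle and over no other. In $\pi_1(V)$, it is a product of conjugates of attaching circles of $2$-handles and of their inverses.

A blow-up adds a $2$-handle attached along a $(-1)$-framed unknot $K$. Sliding it over the old $2$-handles makes $K$ homotopic to $\gamma$ in $V$. The two knots then differ by isotopy and crossing changes.

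If we blow up again and slide two strands of $K$ over the new handle, a full twist is inserted between them. Any crossing is, from a suitable direction, a half twist of the opposite hand, so every crossing of $K$ can be changed in this way. After finitely many steps $K$ is isotopic to $\gamma$, and its handle cancels the chosen $1$-handle. Repeat this for the remaining $1$-handles.
\end{proof}

\section{Two models in the plane}\label{sec:models}

In this section we work on $(\R^2,dq\wedge dp)$ and write $w=(q,p)$.

\subsection{A well with two extra fixed points}

\begin{lemma}\label{lem:well}
Given $N\geq1$, let $R=120N$, $\kappa=10NR$ and $\eta=1/(8\kappa R)$. There are a constant $C$ and a pair $Y$ of functions $\R^2\to[0,C]$ with the following properties.
\begin{itemize}
\item[(Y1)] $Y=0$ on a closed disc $\Delta_0$ centred at $0$, and $Y=C$ outside an open disc $\Delta_1$ with $\Delta_0\subset\Delta_1\subset\{|q|<2R\}$. Near $\partial\Delta_0$ and $\partial\Delta_1$, the functions $Y_1$ and $Y_2$ coincide and are non decreasing along the rays from $0$.
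\item[(Y2)] $Y_1\geq4$ outside $[-2,2]\times[-2\eta,4]$, and $Y_2\geq 2\kappa p-\frac12$ on $\{p\leq6\}$.
\item[(Y3)] $\phi_Y$ has exactly two fixed points in $\Delta_1\setminus\Delta_0$. They are non degenerate and have opposite signs.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a family of circles of radius $r$ and centre $(0,y(r))$, with $|y'|<1$. These circles are nested. In the coordinates $w=(r\cos\alpha,\,y(r)+r\sin\alpha)$, the area form is $r(1+y'\sin\alpha)\,dr\wedge d\alpha$. We measure arcs on each circle with the probability measure
\begin{equation}\label{eq:measure}
(1+y'(r)\sin\alpha)\,\frac{d\alpha}{2\pi}.
\end{equation}
The time one map of a function $\Psi(r)$ then turns each circle by the amount $\Psi'(r)/2\pi r$, which we call its rotation number.

\smallskip
\emph{Definition of $Y$.} Let $r_0=\eta/4$. Choose a function $d$ on $[0,2R]$ with $0<d'\leq1$ and $d(R)\geq5$, such that
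$$
d(r)=r \text{ near } 0,\qquad d(r)=\eta r\text{ on }[r_0,1],\qquad d(r)\leq\eta r+\frac{6r^2}{R^2}\text{ on }[1,R].
$$
We use two families of closed discs of radius $r$:
\begin{itemize}
\item $K_1(r)$, for $1\leq r\leq2$, centred at $(0,(1-\eta)r)$;
\item $K_2(r)$, for $0\leq r\leq 2R$, centred at $(0,d(r)-r)$.
\end{itemize}
The top of $K_2(r)$ is at height $d(r)$. Let $r_1$ and $r_2$ be the corresponding radius functions. The annulus $A=\{1\leq r_1\leq2\}$ surrounds $K_2(r_0)$ and lies in the interior of $K_2(R)$.

Choose $\lambda:[1,2]\to[0,\frac12]$, vanishing near both ends, that rises to $\frac12$, stays there, and comes back to $0$. We require that $\lambda'\neq0$ wherever $0<\lambda<\frac12$, and that $\int 2\pi r\lambda\,dr\geq4$. The latter is possible since $3\pi/2>4$.

On $\{r_0\leq r_2\leq R\}$, let $Y_2$ be a function of $r_2$ with rotation number $\frac12$. On the same set, let $Y_1$ be a function of $r_1$ with rotation number $\lambda$ on $A$, and be locally constant outside $A$.

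On $\{r_2\leq r_0\}$ and $\{R\leq r_2\leq 2R\}$, let both $Y_i$ be non decreasing functions of $r_2$. We take them equal to $0$ on a very small disc $\Delta_0$, to a common constant $C$ outside the interior $\Delta_1$ of $K_2(2R)$, and to each other near $\partial\Delta_0$ and $\partial\Delta_1$. In the rest of these two regions, we take the sum of their rotation numbers in $(0,1)$. There is room for $Y_1$ to catch up with $Y_2$, because $0<Y_2-Y_1<\frac{\pi}{2}R^2+1$ on $\partial K_2(R)$, while the outer region has area $3\pi R^2$. Property (Y1) is clear.

\smallskip
\emph{Proof of (Y2).} The first inequality holds outside $K_1(2)$, which lies in the given rectangle. Note that $12\kappa=R^2$. At a point with $r_2=r\leq R$, we have $Y_2\geq r^2-\frac14$ and
$$
2\kappa p\leq2\kappa\, d(r)\leq \tfrac14+r^2.
$$
Outside $K_2(R)$, we have $Y_2\geq R^2-\frac14=12\kappa-\frac14$. The second inequality follows in both cases.

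\smallskip
\emph{Proof of (Y3).} Let $\phi_i$ be the time one map of $Y_i$, and let $\sigma(q,p)=(-q,p)$. A point of $\Delta_1\setminus(\Delta_0\cup A)$ is turned along its $r_2$-circle by an amount in $(0,1)$, so it is not fixed.

Let $w\in A$ be fixed. Then $w$ and $\phi_1(w)$ lie on the same $r_1$-circle and on the same $r_2$-circle. They are distinct, since $\phi_2$ turns by $\frac12$. The two circles have distinct centres on the $p$-axis, so $\phi_1(w)=\sigma w$. The fixed points in $A$ are therefore the solutions of
\begin{equation}\label{eq:symmetric}
\phi_2(\sigma w)=w,\qquad \phi_1(w)=\sigma w .
\end{equation}

The first equation says that $w$ and $\sigma w$ cut their $r_2$-circle into two arcs of equal measure. By \eqref{eq:measure}, their angles are $\alpha$ and $\pi-\alpha$, where $\alpha$ is the unique solution of $\alpha=(d'-1)\cos\alpha$. Since $-\frac\pi2<\alpha\leq0$, their height is at most $d(r_2)-r_2$. As $A\subset\{p\geq-2\eta\}$, this forces $r_0<r_2<1$. In this range the $r_2$-circles are homothetic about the origin. Hence, in $A$, the first equation defines two rays from the origin, exchanged by $\sigma$ and contained in $\{p<0\}$.

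The $r_1$-circles are homothetic too. The lower arc cut on them by these rays thus has a constant measure $\lambda_*$. This arc lies in the lower half of the circle, so $0<\lambda_*<\frac12$ by \eqref{eq:measure}. Since $\lambda\leq\frac12$, the second equation holds if and only if $w$ is the starting point of the lower arc and $\lambda(r_1(w))=\lambda_*$. There are exactly two such points.

Suppose $d\phi_Y$ fixes a vector $\dot w$ at one of them. The vectors $d\phi_1(\dot w)$ and $d\sigma(\dot w)$ have the same images under $dr_1$ and $dr_2$. They are therefore equal, since the two circles are transverse. So $\dot w$ solves the linearization of both equations \eqref{eq:symmetric}. The map $\phi_2\sigma$ is a reflection on each $r_2$-circle, so the first equation makes $\dot w$ tangent to the ray. The second then gives $\dot w=0$, because $\lambda'\neq0$.

Finally, replace $\lambda$ by $t\lambda$ and let $t$ decrease to $0$. No fixed point crosses $\partial A$, and none is left in $A$ at the end. The two signs thus add up to zero.
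\end{proof}

\subsection{Reaching the level zero from above}

Let $P(\nu)$ be a path of pairs. The \emph{drift} of a closed orbit $x$ of $P(\nu)$ is
$$
\int_0^1\partial_\nu P_1(x(t))\,dt+\int_1^2\partial_\nu P_2(x(t))\,dt .
$$
The next lemma gives a path that behaves like an increasing one as far as closed orbits are concerned. Nevertheless, it goes from a positive constant to a pair that vanishes on a disc.

Fix $1\leq N'\leq N$ and let $q_i=10Ri$ for $1\leq i\leq N'$. Let $\hat Y$ be the pair equal to $Y(q-q_i,p)$ on each of the disjoint discs $\Delta_1+(q_i,0)$, and to $C$ elsewhere.

\begin{lemma}\label{lem:path}
There are a closed topological disc $\Delta$ containing the points $(q_i,0)$ in its interior, a closed disc $\Phi$ containing $\Delta$ and the discs $\Delta_1+(q_i,0)$, and a smooth path $P(\nu)$, $\nu\geq-7$, of pairs of functions that are constant outside $\Phi$, such that:
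\begin{itemize}
\item[(P1)] for $\nu\leq-5$, $P(\nu)$ is a constant $c(\nu)\geq\frac1{10}$, and $c'>0$;
\item[(P2)] for $\nu\geq-1$, $P(\nu)$ is a fixed pair $X$, with $0\leq X\leq\frac12\hat Y$ and $X=0$ on $\Delta$;
\item[(P3)] $\partial_\nu P\geq0$ outside $[-5,-2]\times\Phi$, and for $\nu\in[-5,-2]$ every closed orbit of $P(\nu)$ has positive drift.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U=(q_1-3,q_{N'}+3)\times(-3\eta,5)$. Take for $\Delta$ a thin neighbourhood of $[q_1,q_{N'}]\times\{0\}$. Let $\chi_0$ be a cutoff function equal to $0$ on $\Delta$ and to $1$ outside a compact subset of $U\cap\{\kappa p<\frac14\}$. Set $X=\frac12\chi_0\hat Y$. By (Y2), $X_1\geq2$ outside a compact subset of $U$, and $X_2\geq\kappa p-\frac14$ on $\{p\leq6\}$.

Choose a function $Z_1\leq1$, equal to $1$ outside a compact subset of $U$ and to $-1$ on $\{X_1<2\}$. Choose compactly supported cutoff functions $\chi_1,\chi_2$ such that
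\begin{itemize}
\item $\chi_2$ is supported in $\{-4\eta<p<6\}$ and equals $1$ near $\overline U+[-\kappa,\kappa]\times\{0\}$;
\item $\chi_1$ equals $1$ on the support of $\chi_2$ and on the discs $\Delta_1+(q_i,0)$.
\end{itemize}
Let $\Phi$ be a disc containing the support of $\chi_1$, and set
$$
Z_2=-\chi_1+\chi_2\cdot(\kappa p+\tfrac12).
$$
Since $4\kappa\eta\leq\frac12$, we have $Z_2\geq-\chi_1$. The above bounds on $X$ give $Z+\frac15\leq X$; where $\chi_1<1$, use $X_2=C/2\geq2$. The time one map of $Z_2$ translates $\overline U$ horizontally by $\kappa$, which exceeds its width. Thus it \emph{displaces} $\overline U$.

Fix $c:[-7,-1]\to[\frac1{10},\frac15]$ with $c'>0$. For $\nu\leq-2$, let $P(\nu)=c(\nu)+Q(\nu)$. Here $Q=0$ for $\nu\leq-5$, and on the three following unit intervals $Q$ runs monotonically along the segments
$$
(0,0)\longrightarrow(\chi_1,-\chi_1)\longrightarrow(1,Z_2)\longrightarrow(Z_1,Z_2),
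$$
being stationary near the vertices. On $[-2,-1]$, let $P=(1-\theta)(c+Z)+\theta X$, where $\theta(\nu)$ is a cutoff function rising from $0$ to $1$.

The path is non decreasing, except inside $\Phi$ along the first and third segments. Along the first segment, $\chi_1$ is constant on every orbit, so the drift is $2c'$. Along the second, it is at least $2c'$. Along the third, the flow of $P_1$ is supported in $U$, and the time one map of $P_2$ displaces $\overline U$. A closed orbit therefore spends its first half outside $U$, where $\partial_\nu Q_1=0$, and its drift is again $2c'$.
\end{proof}

\section{Construction of the diffeomorphism}\label{sec:construction}

Fix a positive generating system for $G=\pi_1(M_0)$ with $l+k=\rho^+(G)$. By minimality every word contains a letter, and we discard the letters that occur in no word. Let $N_j$ be the total number of occurrences of $t_j$, and let $N\ge1$ be an upper bound for the $N_j$.

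We apply lemma \ref{lem:well} with this $N$, and lemma \ref{lem:path} with $N'=N_j$ for each $j$. The index $j$ is omitted from $\hat Y$, $P$, $\Delta$ and $\Phi$. Choose a closed disc $\Phi'$ containing $\Phi$ in its interior. Let $I=[-3R,3R]$, and let $J$ be a segment whose interior contains the segments $I+q_i$ and the projection of $\Phi'$ to the $q$-axis.

\subsection{From words to symplectic discs}

\subsubsection{A function}
Take disjoint regular neighbourhoods $U_-$ and $U_+$ of two bouquets of circles in $M_0$. The first represents $a_1,\dots,a_l$, and the second represents $\rho(G)$ generators of $G$. By lemma \ref{lem:handles} applied upside down, a blow-up of their complement is built on $\partial U_-$ with handles of index $1$ and $2$ only. Blow up $k$ more times. This adds $k$ \emph{special} $2$-handles, attached along a trivial link.

On the resulting symplectic manifold $(M,\omega)$ we get a Morse function $f$ and a gradient-like vector field $\xi$. We arrange the critical values as follows:
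\begin{itemize}
\item below $-10$, the minimum and the $l$ points of index $1$ of $U_-$;
\item at level $20$, the $k$ special points;
\item above $21$, the $\rho(G)$ points of index $3$ and the maximum of $U_+$;
\item in $(-1,0)$, all the other points, which have index $1$ or $2$.
\end{itemize}
Let $W=f^{-1}([-1,1])$ and $\Sigma=f^{-1}(1)$. Then $\pi_1(W)=G$, and $\pi_1(\Sigma)\to G$ is onto. As a base point we use a small ball $\mathfrak b\subset\Sigma$, all of whose points flow down to the level $-10$.

We thicken each special point into a critical disc. In coordinates $(z,w)\in\R^2\times\R^2$ on its handle, we take $f=20-|z|^2+f_0(|w|)$, where $f_0=0$ on $[0,4R]$ and $f_0'>0$ beyond. On $\{|w|\leq4R\}$ we take $\xi=-z\,\partial_z$.

\subsubsection{Boxes}
For each $j$, choose an arc in $\Sigma$ with ends in $\mathfrak b$ that represents $g_j$. Thicken these arcs into disjoint positively oriented \emph{boxes} $[-6,6]\times\Pi$ with coordinates $(s,w)$, whose parts $\{|s|\geq1\}$ lie inside $\mathfrak b$. Here $\Pi\subset\R^2$ is a large disc, containing the $5R$-neighbourhood of $J\times\{0\}$. The $j$-th box contains $N_j$ \emph{strands} $[-6,6]\times\{(q_i,0)\}$, which we assign to the occurrences of $t_j$.

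Each word $v_i$ is spelled by an embedded arc in $\Sigma$. For a letter $t_j$, the arc follows the assigned strand with $s$ increasing. For an element of $G$, it follows a path representing that element outside the boxes. We take these $k$ arcs disjoint.

Close up each arc by returning along a parallel copy, pushed out of the boxes in the $p$ direction. The resulting knots $\gamma_1,\dots,\gamma_k$ bound disjoint ribbons, so they form a trivial link. The return path is trivial in $G$ by condition (1) of definition \ref{def:system}, so $\gamma_i$ still spells $v_i$.

After changing $\xi$ between the levels $15$ and $19$, we may assume that the special handles are attached along the $\gamma_i$. We may also assume that their attaching tubes $\{|w|\leq4R\}$ meet the boxes only around the strands, and that the coordinate $w$ of a tube is that of the box up to translation by $(q_i,0)$. Any twisting of the framing is placed outside the boxes.

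\subsubsection{Charts}
Extend these coordinates along the flow lines of $\xi$, and use $u=f$ as a further coordinate. The $j$-th box gives a chart $O_j\times\Pi$, where $O_j$ is a copy of
$$
O=\{(s,u):\ |s|\leq6,\ -8\leq u\leq14,\ \text{ and } u\geq\tfrac12\text{ if }|s|<1\}.
$$
The flow lines descending from the $i$-th critical disc give a chart $D_i\times\{|w|\leq4R\}$. We stop them at the level $\frac12$, except over the parts $1\leq|s|\leq6$ of the strands, where we continue to the level $-8$. Thus $D_i$ is a disc containing one copy of $O$ for each occurrence of a letter in $v_i$, and the transition maps are translations in $q$.

We write $z$ for a point of $D_i$ or $O_j$, and extend $s$ to an angular coordinate on $D_i\setminus\{0\}$. This is possible because the words are positive. Let
$$
S=\bigcup_i D_i\times I\times\{0\}\ \cup\ \bigcup_j O_j\times J\times\{0\}.
$$
It is a compact hypersurface of $M$, near which $p$ and $dq$ are well defined.

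\begin{lemma}\label{lem:form}
After pulling $\omega$ back by a diffeomorphism of $M$, we have $\omega=\Omega+dq\wedge dp$ near $S$, where in each chart $\Omega$ is an area form in the variable $z$.
\end{lemma}

\begin{proof}
All copies of $O$ induce the same orientation on $D_i$. There is therefore a form $\omega_0=\Omega_0+dq\wedge dp$ of the required type near $S$, and we choose the sign of $\Omega_0$ so that it orients $M$ as $\omega$ does.

Pick an interior point $o_j$ in each $O_j$. Let $\Gamma\subset S$ be the graph made of the segments $\{o_j\}\times J$ and of a tree in each $D_i\times\{0\}$ joining the copies of the $o_j$. There is a diffeomorphism $\Xi$ of $M$, isotopic to the identity, such that $\Xi^*\omega=\omega_0$ near $\Gamma$. This follows from Darboux's theorem at the vertices and the isotropic neighbourhood theorem along the edges \cite{MS}. The framings of the edges can be matched since $\pi_1(SL_2(\R))\to\pi_1(GL_3^+(\R))$ is onto.

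Now shrink $S$ into this neighbourhood of $\Gamma$. First contract each $O_j$ towards $o_j$ and, compatibly, each $D_i$ towards its tree. Then shorten the segments $I$ away from the copies of the $o_j$. We obtain an embedding $\iota:S\to S$, isotopic to the identity, that sends $q$-segments into $q$-segments. The closed form $(\Xi\iota)^*\omega$ on $S$ has kernel $\partial_q$, so it is an area form $\Omega$ in $z$, with the sign of $\Omega_0$.

By the neighbourhood theorem for hypersurfaces \cite{MS}, $\Xi\iota$ extends to a symplectic embedding of a neighbourhood of $S$ endowed with $\Omega+dq\wedge dp$. This embedding preserves the orientation, and its restriction to $S$ is isotopic to the inclusion. Its germ along $S$ therefore extends to a diffeomorphism of $M$.
\end{proof}

\subsection{From discs to Hamiltonians}

Choose a non increasing function $e(\nu)\geq0$, vanishing for $\nu\geq-1$, and so steep on $[-5,-2]$ that $\partial_\nu(P-e)\geq0$ everywhere. Then choose $\psi:\R\to\R$ with $\psi=0$ on $[-1,1]$ and $\psi'>0$ elsewhere, such that
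$$
\psi(-6)\leq-e(-7),\qquad \psi(3)\leq\tfrac1{10},\qquad \psi(11)\geq\tfrac C2,
$$
and $\psi(u)=C+u-20$ near $20$.

Define a pair $F^\flat$ on $D_i\times\R^2$ by
$$
F^\flat=\psi(u)\ \text{ for }u\leq1,\qquad F^\flat=\psi(u)\,Y(w)/C\ \text{ for }u\geq1,
$$
and on $O_j\times\R^2$ by the same formulas with $\hat Y$. We modify it over each $O_j$.

Let $\mu(s)\in[0,9]$ equal $9$ for $|s|\leq2$ and $0$ for $|s|\geq3$, and set
$$
\nu=u-\mu(s).
$$
Choose cutoff functions as follows:
\begin{itemize}
\item $\theta_0(s)$ is $0$ for $|s|\leq3$ and $1$ for $|s|\geq4$;
\item $\theta_1(\nu)$ rises from $0$ to $1$ on $[-7,-6]$;
\item $\theta_2(u)$ falls from $1$ to $0$ on $[11,12]$;
\item $\theta_3(s)$ is $1$ near $[-4,4]$ and is supported in $(-5,5)$;
\item $\theta_4(w)$ is $1$ near $\Phi$ and is supported in the interior of $\Phi'$.
\end{itemize}
With $\Theta=\theta_1\theta_2\theta_3\theta_4$, let
\begin{equation}\label{eq:F}
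F=(1-\Theta)\,F^\flat+\Theta\,\big(P(\nu)-\theta_0(s)e(\nu)\big).
\end{equation}
The support of $\Theta$ lies over the interior of $O_j$, since $u\geq2$ on it when $|s|\leq2$. Away from the $O_j$, let $F=F^\flat$. In each $O_j\times\R^2$, consider the sets
$$
\mathcal B=\{|s|\leq4,\ -5\leq\nu\leq-2\}\times\Phi,\qquad
\mathcal T=\{|s|\leq2,\ 3\leq u\leq4\}\cup\{u\leq-7\}.
$$

\begin{lemma}\label{lem:monotone}
We have $\partial_uF\geq0$ outside $\mathcal B$, and $\partial_uF>0$ on $\mathcal T$.
\end{lemma}

\begin{proof}
Where $\Theta\neq 0$ and outside $\mathcal B$, the two pairs interpolated in \eqref{eq:F} are non decreasing in $u$. It remains to check the sign of $\partial_u\Theta\cdot(P-\theta_0e-F^\flat)$.

Suppose $-7\leq\nu\leq-6$. If $|s|\leq3$, then $u\leq3$ and $\theta_0=0$, so $F^\flat\leq\frac1{10}\leq P$. If $|s|\geq3$, then $u=\nu$, so $F^\flat\leq-e(-7)\leq P-\theta_0e$. Suppose now $11\leq u\leq12$. Then $\nu\geq2$, so $P-\theta_0e=X\leq\frac12\hat Y\leq F^\flat$. The term is thus non negative in all cases.

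On the two parts of $\mathcal T$, $F$ equals $(1-\theta_4)\psi(u)+\theta_4c(\nu)$ and $\psi(u)$ respectively. Both have positive $u$-derivative.
\end{proof}

For small $\eps>0$, define a pair $H$ on $M$ by
$$
H=\eps\,F(z,q,p/\eps)\ \text{ near }S,\qquad H=\eps\,\psi\circ f\ \text{ elsewhere}.
$$
The two formulas agree outside a compact part of the region where lemma \ref{lem:form} applies. From now on, subsets of the plane such as $\Delta$ or $\Phi'$, and the function $\theta_4$, are transported to $M$ by the rescaled coordinates $(q,p/\eps)$.

In these coordinates, the motion in the plane is that of the pair $F(z,\cdot)$, and $z$ moves with speed $O(\eps)$. Writing $\Omega=\varpi(z)\,ds\wedge du$, we have, for any Hamiltonian $H'$ and with a fixed sign convention,
\begin{equation}\label{eq:sdot}
\dot s=\varpi(z)^{-1}\,\partial_uH'.
\end{equation}

The pair $H$ is very degenerate, and we perturb it by a function $h_0$. Choose a cutoff function $\theta_5(s,u)$ on $O$ which
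\begin{itemize}
\item is $0$ on $\{|s|\leq\frac32,\ u\leq3\}$ and near $u=-8$;
\item is $1$ on $\{u\geq4\}$ and on $\{|s|\geq2,\ u\geq-7\}$;
\item satisfies $\partial_u\theta_5=0$ outside $\mathcal T$.
\end{itemize}
In each special handle, with its original coordinates, let $\beta=\beta_0(|z|)\beta_1(w)$. Here $\beta_0$ is a non increasing cutoff function with small support, equal to $1$ near $0$, and $\beta_1\geq0$ is compactly supported and equals $|w|^2$ near $\{|w|\leq4R\}$. Set
$$
h_0=f+\beta-\mu\,\theta_2\,\theta_4\,\theta_5 ,
$$
the last term being present in each chart $O_j\times\Pi$. Near $S$ and outside $\mathcal T$, we have $\partial_uh_0\geq1$.

\subsection{The fixed points}

\begin{proposition}\label{prop:fixed}
Let $\eps$ be small enough. For all sufficiently small $\tau>0$, the fixed points of $\phi_{H+\tau h_0}$ are:
\begin{enumerate}
\item the non special critical points of $f$;
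\item the centres of the discs $D_i\times\{0\}$, which are critical points of $h_0$ of index $2$;
\item for each $i$, two further points of opposite signs.
\end{enumerate}
All are non degenerate and have contractible orbits. The signs of the points in (1) and (2) are given by their Morse indices.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the union of the sets $(D_i\cap\{u\geq1\})\times\overline{\Delta}_1$ and of the supports of $\Theta$ and $\mu\theta_2\theta_4\theta_5$.

\smallskip
\emph{Orbits avoiding $\mathcal K$.} They are orbits of the $C^2$-small function $\eps\,\psi\circ f+\tau(f+\beta)$, so the closed ones are its critical points. Away from the support of $\beta$, these are the critical points of $f$, with the same indices. On the support of $\beta$ the function is $(\eps+\tau)f+\tau\beta$ up to a constant. For small $\tau$, its only critical point there is $z=w=0$, which belongs to $\mathcal K$. This gives (1).

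\smallskip
An orbit that meets $\mathcal K$ stays in one chart. Indeed, for $\tau=0$ the point $z$ moves by $O(\eps)$, and there is no motion in the plane outside $\Delta_1$ (resp.\ $\Phi'$). The same conclusion follows for small $\tau$.

\smallskip
\emph{Orbits meeting $\mathcal B$.} Take first $\tau=0$, and suppose there are closed orbits meeting $\mathcal B$ for a sequence $\eps\to0$. In the rescaled coordinates, a subsequence converges to a constant $z_0=(s_0,u_0)$ together with a closed orbit $x$ of $F(z_0,\cdot)$ in $\Phi$. Since $\Theta=1$ near $\mathcal B$, $x$ is a closed orbit of $P(\nu_0)$ for some $\nu_0\in[-5,-2]$. The total change of $s$ along each orbit is zero. Dividing it by $\eps$ and using \eqref{eq:sdot}, we get in the limit
$$
\mathrm{drift}(x)-2\theta_0(s_0)e'(\nu_0)=0 .
$$
This contradicts (P3), since $e'\leq0$. So for small $\eps$ no closed orbit meets $\mathcal B$. As $\mathcal B$ is compact, this remains true for small $\tau$.

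\smallskip
\emph{Other orbits with $z\neq0$.} For small $\tau$, lemma \ref{lem:monotone} gives $\partial_u(H+\tau h_0)>0$ outside $\mathcal B$. On $\mathcal T$ this comes from $H$, and elsewhere from $h_0$. By \eqref{eq:sdot}, $s$ is strictly monotone along an orbit that meets $\mathcal K$ and avoids $\mathcal B$. Near the centre of $D_i$ the Hamiltonians depend on $z$ only through $u=20-|z|^2$, so the angular speed is uniformly small there too. The orbit cannot make a full turn, and it is not closed.

\smallskip
\emph{Orbits with $z=0$.} In the rescaled coordinates, they are the orbits of the pair $Y+\frac\tau\eps(q^2+\eps^2p^2)$. For small $\tau$, the closed ones lie near closed orbits of $Y$. Near $\Delta_0$ and near the complement of $\Delta_1$, the two functions of this pair coincide, have small first and second derivatives, and increase strictly along rays, by (Y1). Only the origin is fixed there, which gives (2).

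The two fixed points of (Y3) persist. At each of them, the linearized return map is the direct sum of the planar one and of a rotation of the $z$-plane by a small non zero angle. Such a rotation contributes a positive factor to $\det(1-d\phi)$. This gives (3), and these orbits lie in a disc.
\end{proof}

\subsection{Proof of theorem \ref{thm:precise}}

Fix $\eps$ as in proposition \ref{prop:fixed}, and let $\mathcal Z=\{H_1=H_2=0\}$. In the interior of $\mathcal Z$ the perturbation $h_0$ can be changed at will. We use this freedom to remove the points of index $1$ lying in $W$.

\smallskip
\emph{A cobordism inside $\mathcal Z$.} In each chart $O_j\times\Pi$, define two \emph{holes} and one \emph{rod} by
$$
\{1\leq\pm s\leq5,\ |u|\leq1\}\times\Phi'
\qquad\text{and}\qquad
\{|s|\leq5,\ |\nu|\leq1\}\times\Delta .
$$
Let $W'$ be the closure of the complement of the holes in $W$. On $W'$ we have $H=0$ and $h_0=f$.

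On a rod we have $h_0=\nu$ and $P-\theta_0e=X=0$. Moreover $\Theta=1$ there if $|s|\leq4$, and $F^\flat=0$ if $|s|\geq3$. So the rods lie in $\mathcal Z$ too. They meet $W'$ only along their ends $s=\pm5$.

The union $B_0$ of $W'$ and the rods, with the function $h_0$, is therefore a cobordism contained in $\mathcal Z$. Its critical points are those of $f$ in $W$. Its lower boundary is obtained from $f^{-1}(-1)$ by removing $2m$ balls and attaching $m$ one-handles, and it is connected.

The holes are neighbourhoods of arcs, so removing them does not change the fundamental group of $W$. Hence
$$
\pi_1(B_0)=G*\langle t_1,\dots,t_m\rangle ,
$$
where $t_j$ runs through the $j$-th rod and is closed up below $\mathfrak b$. The image of $\pi_1(\partial_-B_0)$ contains all the $a_i$ and all the $t_j$.

Put $\nu=u$ outside the $O_j$, and let $D_i'=(D_i\cap\{\nu\geq\frac12\})\times\{0\}$. Both pairs in \eqref{eq:F} vanish near $D'_i$, so $D_i'$ lies in the interior of $\mathcal Z$. On this disc, $h_0$ increases strictly from the boundary to the centre. It is thus a descending disc of the critical point (2) of proposition \ref{prop:fixed}. Its boundary lies in the level $h_0=\frac12$ of $B_0$. It follows $\gamma_i$, except that it passes through a rod where $\gamma_i$ passes through a box. So it represents $v_i$, up to conjugation.

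Lower the critical value at the centre of each $D'_i$ to $\frac34$, by a modification supported in a small neighbourhood of $D_i'$ that creates no critical point \cite[\S4]{Milnor}. Call the new function $h_1$. Add to $B_0$ the points of these neighbourhoods where $h_1\leq1$. We obtain a cobordism $(B,h_1)$ inside $\mathcal Z$, which is $B_0$ with $2$-handles attached along the $\partial D_i'$. Therefore
$$
\pi_1(B)=E .
$$
By condition (2) of definition \ref{def:system}, $\pi_1(\partial_-B)\to\pi_1(B)$ is onto.

\smallskip
\emph{Cancellation.} The critical points of $h_1$ in $B$ have index $1$ or $2$. By lemma \ref{lem:handles}, after blowing up points in the interior of $B$, we can replace $h_1$ by a Morse function $h$ with only points of index $2$ in $B$. We extend $h$ by $h_1$ outside $B$. The blow-ups are performed in small Darboux balls where $H$ vanishes, so $H$ extends by zero to the new symplectic manifold.

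All the changes from $h_0$ to $h$ take place in a compact subset of the interior of $\mathcal Z$. We enlarge it to contain the critical points of $h_0$ in $B$. For small $\tau$, an orbit of $H+\tau h$ that meets this set stays in the interior of $\mathcal Z$. If it is closed, it is a critical point of $h$. All other closed orbits are described by proposition \ref{prop:fixed}.

Consequently $\phi_{H+\tau h}$ is non degenerate, and its fixed points have contractible orbits. Its negative fixed points are the $l$ points of index $1$ in $U_-$, one point for each of the $k$ discs $D_i$, and the $\rho(G)$ points of index $3$ in $U_+$. Their number is $\rho^+(G)+\rho(G)$. \qed

\section{The groups and the proof of theorem \ref{thm:groups}}\label{sec:groups}

Let $L=\langle a,b\mid a^2=b^2=(ab)^6=1\rangle$ be the dihedral group of order $12$, and let
$$
c_1=a,\qquad c_2=b,\qquad c_3=(ab)^3,\qquad c_4=(ab)^2 .
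$$
For $1\leq i\leq n$, let $Q_{i1},Q_{i2},Q_{i3}$ be copies of the symmetric group $\mathfrak S_3$, and let $Q_{i4}$ be a copy of the alternating group $\mathfrak A_4$. Identify $\langle c_j\rangle$ with a subgroup of $Q_{ij}$ of the same order. This subgroup is maximal. It is also malnormal: it meets trivially its conjugate by any element of $Q_{ij}\setminus\langle c_j\rangle$.

Let $G_n$ be obtained by amalgamating the $4n$ groups $Q_{ij}$ with $L$ along these subgroups. It is the fundamental group of a finite tree of finite groups, so it is finitely presented and virtually free.

\subsection{Few relations}

\begin{lemma}
We have $\rho^+(G_n)\leq3n+3$.
\end{lemma}

\begin{proof}
Pick $g_{ij}\in Q_{ij}\setminus\langle c_j\rangle$, and let $y_{ij}=g_{ij}^{-1}c_jg_{ij}$. Then $c_j$ and $y_{ij}$ generate $Q_{ij}$. Introduce letters $t_{ij}$ with values $g_{ij}$, and set
$$
x_{ij}=t_{ij}\,y_{ij}\,t_{ij}^{-1}\,c_j^{-1}.
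$$
Each $x_{ij}$ becomes trivial under the substitution. We impose the $3n$ relations
$$
x_{i1}=x_{i2}=x_{i3}=x_{i4}\qquad(1\leq i\leq n).
$$

Fix $i$, and let $x$ be this common value in the quotient $E$. The element $xc_j$ is conjugate to $y_{ij}$. Hence $(xa)^2=(xb)^2=1$, so $a$ and $b$ both conjugate $x$ to $x^{-1}$. It follows that $ab$ commutes with $x$, and so do $c_3$ and $c_4$. Now $(xc_3)^2=1$ gives $x^2=1$, and $(xc_4)^3=1$ gives $x^3=1$. Thus $x=1$.

Therefore $y_{ij}=t_{ij}^{-1}c_jt_{ij}$ in $E$, and $E$ is generated by $a$, $b$ and the letters. This is a system of type $(2,3n)$, and remark \ref{rk:positive} concludes.
\end{proof}

\subsection{Many generators}

\begin{lemma}
We have $\rho(G_n)\geq4n$.
\end{lemma}

\begin{proof}
Let $G=G_n$ act on its Bass--Serre tree $T$. Call a vertex \emph{central} if it is in the orbit corresponding to $L$. A path between two central vertices contains two edges meeting at a non central vertex. By malnormality, a non trivial element of $G$ therefore fixes at most one central vertex.

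Give each finite subgroup $A\subset G$ a weight:
$$
\mathrm{wt}(A)=
\begin{cases}
-1&\text{if $A$ is trivial},\\
0&\text{if $A\neq1$ is cyclic or fixes a central vertex},\\
1&\text{otherwise}.
\end{cases}
$$
The uniqueness of the fixed central vertex implies:
\begin{itemize}
\item[$(*)$] if $A$ has weight $0$ and a non trivial element of $A$ fixes a central vertex $o$, then $A$ fixes $o$.
\end{itemize}

Consider connected $G$-graphs with finitely many orbits of cells, equipped with an equivariant map to $T$ that sends edges to edges. Define the \emph{complexity} of such a graph as
$$
\sum_{v}\mathrm{wt}(G_v)-\sum_e\mathrm{wt}(G_e),
$$
where $v$ and $e$ run over representatives of the orbits of vertices and edges. The groups $Q_{ij}$ have weight $1$, while $L$ and the edge groups have weight $0$. So $T$ has complexity $4n$.

Suppose that $s_1,\dots,s_r$ generate $G$. Start with the set $G/L$ of central vertices. For each $s_i\notin L$, add a free orbit of paths from $gL$ to $gs_iL$, subdivided so as to map onto the geodesics of $T$. The resulting graph is connected, and its complexity is at most $r$.

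If the map to $T$ is not locally injective, there are distinct edges $e=[v_0,v]$ and $e'=[v_0,v']$ with the same image. We \emph{fold} them as in \cite{BF}: for all $g\in G$, identify $ge$ with $ge'$ and $gv$ with $gv'$. If $v$ and $v'$ lie in distinct orbits, these orbits merge and the new stabilizer is $\langle G_v,G_{v'}\rangle$. If $v'=gv$, the stabilizer becomes $\langle G_v,g\rangle$. The same rules hold for the edges.

We claim that a fold does not increase the complexity. By the definition of the weights, the sum over the vertices increases by at most $1$. If $G_e$ or $G_{e'}$ is trivial, the sum over the edges increases by exactly $1$, and the claim holds.

Otherwise the sum over the edges is unchanged, and we must check that the sum over the vertices does not increase. The groups $G_v$ and $G_{v'}$ are then non trivial, so this is clear if one of them has weight $1$. Suppose both have weight $0$. By $(*)$, they both fix the central end $o$ of the image of $e$. If $v$ and $v'$ lie in distinct orbits, the new stabilizer fixes $o$. If $v'=gv$, then $G_{v'}$ fixes both $o$ and $go$, so $go=o$, and the new stabilizer fixes $o$ again. In both cases it has weight $0$, which proves the claim.

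The sum $\sum_e1/|G_e|$ is a multiple of $\frac16$ and decreases at each fold. After finitely many folds the map is therefore locally injective, hence an embedding. Its image is a subtree containing all the central vertices, so it is $T$. Comparing complexities gives $4n\leq r$.
\end{proof}

These two lemmas prove theorem \ref{thm:groups}, and the proof of theorem \ref{thm:main} is complete.

\end{document}
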